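\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.7cm]{geometry}
\usepackage{enumitem}
\usepackage{hyperref}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=2.4em}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb F}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Pc}{\mathcal P}
\newcommand{\Bc}{\mathcal B}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Oc}{\mathcal O}
\newcommand{\Tc}{\mathcal T}
\newcommand{\Wc}{\mathcal W}
\newcommand{\Hh}{\widehat H}
\newcommand{\im}{\operatorname{im}}
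\newcommand{\rk}{\operatorname{rank}}
\newcommand{\crl}{\operatorname{cr}}

\title{Growth of closed geodesics on reversible Finsler spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $F$ be a reversible Finsler metric on $S^n$ with $n\geq3$, for example any Riemannian metric. We prove that the sum of the reciprocal lengths of its geometrically distinct prime closed geodesics diverges. No curvature or non-degeneracy assumption is needed. If $F$ is bumpy, we prove that the part of this sum with lengths at most $t$ is at least $a\log t$ for some $a>0$ and all large $t$. The number of prime closed geodesics then grows at least linearly along a sequence of lengths.
\end{abstract}
\maketitle

\section{Introduction and main results}

\subsection{Introduction}
How many closed geodesics a Finsler sphere must have depends on its reversibility $\lambda=\max\{F(-v):F(v)=1\}$. Katok's metrics, for which $\lambda>1$, have only $2\lfloor(n+1)/2\rfloor$ prime closed geodesics \cite{Katok,Ziller}, and Anosov conjectured that there are never fewer \cite{Anosov}. This is a theorem of Bangert and Long for $n=2$ \cite{BL}. Bounds in higher dimensions require further hypotheses. For instance, Duan, Long and Wang treat bumpy metrics under index conditions \cite{DLW}. Dong and Duan find $n/2+1$ prime closed geodesics when $n$ is even and the flag curvature satisfies $(\lambda/(1+\lambda))^2<K\leq1$ \cite{DD}.

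This paper concerns the case $\lambda=1$, with no assumption on the curvature. Here the multiplicity problem becomes a question of growth. Let $\Pc$ be the set of prime closed geodesics, where two are identified if they differ by a change of initial point or of orientation. Writing $L$ for the length, put
\[
 N(t)=\#\{c\in\Pc:L(c)\leq t\}.
\]
Every Riemannian $S^2$ has infinitely many closed geodesics by the work of Bangert and Franks \cite{Bangert,Franks}. Hingston proved that they grow at least like the prime numbers,
\begin{equation}\label{eq:prime}
 \liminf_{t\to\infty}N(t)\frac{\log t}{t}>0,
\end{equation}
see \cite{H93}, and \cite{DMMS} for reversible Finsler metrics. Albach has since obtained quadratic growth on $S^2$ \cite{Albach}.

For $n\geq3$ much less is known. The Betti numbers of the free loop space of $S^n$ are bounded, so neither the Gromoll--Meyer theorem \cite{GM} nor the estimate of Ballmann and Ziller \cite{BZ} forces any growth. Estimate \eqref{eq:prime} holds if all closed geodesics are hyperbolic \cite{H84}, and the growth is exponential for generic Riemannian metrics \cite{Contreras}. That every Riemannian sphere has infinitely many closed geodesics was proved only recently, in a preprint of OpenAI \cite{OpenAI}. Chen, Deng and Zhang extended this to the simply connected compact rank one symmetric spaces \cite{CDZ}. To our knowledge, no growth estimate for an arbitrary Riemannian metric on $S^n$, $n\geq3$, has appeared.

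Our method builds on these two preprints. From them we take the uniform bound on the lifetime of homology classes, the splitting of the $O(2)$-equivariant cohomology into odd and even parts, and the comparison of a sublevel set with the one of twice the length. Playing a lifetime bound against Smith theory goes back to Shelukhin \cite{Shelukhin} and, for Reeb flows, to \c Cineli, Ginzburg and G\"urel \cite{CGG}. What is new here is a doubling inequality that holds when there are infinitely many closed geodesics and is strict on a set of lengths of positive density.

\subsection{Main results}
Our first result holds for every reversible metric.

\begin{theorem}\label{thm:all}
Let $F$ be a reversible Finsler metric on $S^n$, $n\geq3$. Then
\[
 \sum_{c\in\Pc}\frac1{L(c)}=\infty.
\]
In particular, $\limsup_{t\to\infty}N(t)(\log t)^{1+\varepsilon}/t=\infty$ for every $\varepsilon>0$.
\end{theorem}

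\begin{remark}
Theorem~\ref{thm:all} contains the infinitude theorem of \cite{OpenAI} for $n\geq3$, and it gives in all dimensions the analogue of Euler's theorem on the reciprocals of the primes.
\end{remark}

A metric is bumpy if all its closed geodesics, including iterates, are non-degenerate. For such metrics the growth is faster than that of the primes.

\begin{theorem}\label{thm:bumpy}
Let $F$ be a bumpy reversible Finsler metric on $S^n$, $n\geq3$. There is $a>0$ such that
\[
 \sum_{c\in\Pc,\ L(c)\leq t}\frac1{L(c)}\geq a\log t
\]
for all large $t$. In particular, $\limsup_{t\to\infty}N(t)/t\geq a$.
\end{theorem}

This is a special case of a weighted estimate. For an isolated closed geodesic $c$, let $\mu(c)$ be the total dimension of the mod $2$ local homology of its $O(2)$-orbit, see \eqref{eq:mu}.

\begin{theorem}\label{thm:weighted}
Let $F$ be a reversible Finsler metric on $S^n$, $n\geq3$, with $N(t)<\infty$ for all $t$. There is $a>0$ such that
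\[
 \sum_{c\in\Pc}\ \sum_{1\leq m\leq t/L(c)}\mu(c^m)\geq a\,t\log t
\]
for all large $t$.
\end{theorem}

\begin{corollary}\label{cor:quot}
Theorems~\ref{thm:all} and \ref{thm:bumpy} hold on every manifold covered by $S^n$, $n\geq3$. The conclusion of Theorem~\ref{thm:all} holds for every reversible Finsler metric on every closed three-manifold.
\end{corollary}

\begin{remark}
Katok's metrics show that reversibility cannot be dropped from any of the three theorems, and we prove nothing about Anosov's conjecture. Our estimates for $N(t)$ are averaged ones. We do not obtain the pointwise bound \eqref{eq:prime}.
\end{remark}

\subsection{Outline of the proofs}
Call a homology class of a sublevel set of the energy \emph{transient} if it vanishes in the whole loop space. Transient classes vanish after a bounded increase of the length. So their number at length $t$ is bounded by the local homology of the closed geodesics with length in a window $(t,t+C)$.

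We need such a bound in homology which is equivariant for the reversal of loops. To get it, we multiply the loop space by a sphere of fixed dimension on which the reversal acts freely. No index iteration theory is then required. Let $T(t)$ be the dimension of the space of transient classes in this theory.

The loops fixed by rotation through half a period are the double covers, and Smith theory gives $T(2t)\geq T(t)$. When equality holds, we show that a second quantity $\Phi(t)$ cannot decrease. This quantity is bounded, and it measures how far a certain module over a truncated polynomial ring is from being free. One of the two quantities increases strictly whenever $2t$ lies in a set $\Sigma$ defined by critical levels. An inequality for the loop product shows that $\Sigma$ has positive density. Hence $T(t)$ grows on average at least like $\log t$, which gives Theorems~\ref{thm:bumpy} and \ref{thm:weighted}.

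For Theorem~\ref{thm:all} the weights $\mu$ are not under control. But if $\sum1/L(c)$ converges, then most windows contain only iterates of finitely many fixed geodesics. On these windows $T$ is bounded, and this contradicts the doubling inequality.

\smallskip\noindent
\emph{Organization.} Section~\ref{sec:prelim} collects the facts we use from critical point theory and equivariant cohomology. Section~\ref{sec:length} proves the length estimates. Section~\ref{sec:double} establishes the doubling inequality, and Section~\ref{sec:proofs} derives the main results from it.

\section{Critical point theory and equivariant cohomology}\label{sec:prelim}

Throughout, $n\geq3$, $d=n-1$, and all homology and cohomology groups have coefficients in $\F=\Z/2$. The metric $F$ is reversible, and we assume that
\begin{equation}\label{eq:finite}
 N(t)<\infty\quad\text{for every }t.
\end{equation}
This holds for bumpy metrics, and Theorem~\ref{thm:all} is obvious if it fails.

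\subsection{Sublevel sets and local homology}
Let $\Lambda=H^1(\R/\Z,S^n)$, let $\Lambda^0\cong S^n$ be the constant loops, and put
\[
 E(\gamma)=\frac12\int_0^1F(\dot\gamma)^2,\qquad
 \Lambda^t=\{E<t^2/2\}\quad(t>0).
\]
The group $G=O(2)$ acts by reparametrization and preserves $E$. It contains the involutions
\[
 (\rho\gamma)(s)=\gamma(-s),\qquad(\sigma\gamma)(s)=\gamma(s+\tfrac12).
\]
Set $R=\langle\rho\rangle$ and $D=\langle\rho,\sigma\rangle$. The map $\gamma\mapsto\gamma^2$ identifies $\Lambda^t$ with the fixed set of $\sigma$ in $\Lambda^{2t}$, and it commutes with $\rho$.

Sums over closed geodesics are always taken over $G$-orbits. By \eqref{eq:finite} these orbits are isolated, and their lengths form a closed discrete set. We call $t>0$ \emph{regular} if it is not such a length. If $2t$ is regular, so is $t$. For a closed geodesic $c$, prime or not, put
\begin{equation}\label{eq:mu}
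 \mu(c)=\dim H_*\bigl(\Lambda^{L(c)}\cup G\cdot c,\ \Lambda^{L(c)}\bigr).
\end{equation}

\begin{proposition}[{cf.~\cite{GM,Mercuri,Rad}}]\label{prop:morse}
\leavevmode
\begin{enumerate}
\item For regular $s<t$, the space $H_*(\Lambda^t)$ is finite-dimensional and
\[
 \dim H_*(\Lambda^t,\Lambda^s)\leq\sum_{s<L(c)<t}\mu(c).
\]
\item For each $c\in\Pc$ one has $\sup_m\mu(c^m)<\infty$. If $c^m$ is non-degenerate, then $\mu(c^m)=4$.
\item If $W$ is a neighbourhood of the set of closed geodesics of length $\ell$, then for small $\varepsilon>0$ the set $\Lambda^{\ell+\varepsilon}$ can be deformed into $\Lambda^{\ell-\varepsilon}\cup W$.
\item For large even $k$, the geodesic polygons in $\Lambda^t$ with vertices at the times $i/k$ form a finite-dimensional $D$-manifold. Its inclusion in $\Lambda^t$ is a homotopy equivalence, and so is the induced map on the fixed sets of $\sigma$.
\end{enumerate}
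\end{proposition}

\subsection{The Gysin sequences}
We use Borel cohomology. One has $H^*(BG)=\F[w,u]$, where $w$ and $u$ are the Stiefel--Whitney classes of degrees $1$ and $2$. Restriction to $R$ kills $u$, and $H^*(BR)=\F[w]$. For a pair $X$ of $G$-spaces there are natural exact sequences
\begin{gather}
 \cdots\to H_G^{q-2}(X)\xrightarrow{u}H_G^q(X)\xrightarrow{r}H_R^q(X)\to H_G^{q-1}(X)\xrightarrow{u}\cdots,\label{eq:gysinG}\\
 \cdots\to H_R^{q-1}(X)\xrightarrow{w}H_R^q(X)\to H^q(X)\xrightarrow{\mathrm{tr}}H_R^q(X)\xrightarrow{w}\cdots,\label{eq:gysinR}
\end{gather}
where $r$ is restriction and $\mathrm{tr}$ is the transfer.

Write $H^*(BD)=\F[w,v]$, with $v$ dual to $\sigma$. The class $v$ restricts to the generator on the circle $G/D$. So the Leray--Hirsch theorem gives a natural $w$-linear decomposition
\begin{equation}\label{eq:LH}
 H_D^*(X)=H_G^*(X)\oplus vH_G^*(X).
\end{equation}
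If $\sigma$ acts trivially on $X$, then also
\begin{equation}\label{eq:trivial}
 H_D^*(X)=H_R^*(X)\otimes\F[v].
\end{equation}
Ranks and torsion always refer to the ring $\F[u]$.

\begin{lemma}\label{lem:algebra}
Suppose that $H_R^*(X)$ is finite-dimensional. Let $\Tc$ be the torsion submodule of $H_G^*(X)$ and let $p=\dim r(\Tc)$. Then $H_G^*(X)$ is finitely generated, and
\begin{equation}\label{eq:count}
 \dim H_R^*(X)=\rk H_G^*(X)+2p.
\end{equation}
Every graded submodule $\Wc\subset H_G^*(X)$ satisfies
\begin{equation}\label{eq:special}
 \dim\bigl(r(\Wc)+r(\Tc)\bigr)\leq\rk\Wc+p.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:gysinG}, $r$ embeds $H_G^*(X)/uH_G^*(X)$ in $H_R^*(X)$. Hence $H_G^*(X)$ is a finite direct sum of graded cyclic modules, of which $p$ are torsion. The kernel of $u$ has dimension $p$ and its cokernel has dimension $\rk H_G^*(X)+p$, which gives \eqref{eq:count}. Homogeneous elements of $\Wc$ whose images under $r$ are linearly independent modulo $r(\Tc)$ form part of a basis of the free module $H_G^*(X)/\Tc$. This gives \eqref{eq:special}.
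\end{proof}

The evaluation $\gamma\mapsto\gamma(0)$ is $R$-invariant. Let $h\in H_R^n(\Lambda)$ be the pullback of the generator of $H^n(S^n)$. We also write $h$ for its image in $H^n(\Lambda)$. Note that $h^2=0$.

\section{Length estimates for loop homology}\label{sec:length}

\subsection{Resonance and Rabinowitz loop homology}
With the Chas--Sullivan product,
\[
 H_{*+n}(\Lambda)=\F[A,U]/(A^2),\qquad AU^k\in H_{kd}(\Lambda),\quad U^k\in H_{kd+n}(\Lambda),
\]
see \cite{HR}. Each group $H_q(\Lambda)$ has dimension at most one. Here $A$ is the class of a point, and multiplication by $A$ is the cap product with $h$. For $x\neq0$ let $\crl(x)$ be the infimum of those $t$ for which $x$ comes from $H_*(\Lambda^t)$, and put
\[
 a_k=\crl(AU^k),\qquad b_k=\crl(U^k).
\]

\begin{theorem}[{Hingston--Rademacher \cite[Theorem 1.1]{HR}}]\label{thm:HR}
There is $\tau>0$ such that $a_k-k\tau$ and $b_k-k\tau$ are bounded for $k\geq0$.
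\end{theorem}

Let $\Hh_*^t$ be the Rabinowitz Floer homology of the unit cotangent bundle of $F$ in action less than $t\in\R$. Let $\Hh_*$ be the direct limit as $t\to\infty$. Levels $t$ are tacitly chosen with $|t|$ regular, which can always be achieved by a slight increase.

\begin{theorem}[{cf.~\cite{CFO,CO,CHO,Uebele}}]\label{thm:RFH}
\leavevmode
\begin{enumerate}
\item There are associative products $\Hh_i^s\otimes\Hh_j^t\to\Hh_{i+j-n}^{s+t}$, compatible with increasing $s$ and $t$. They have a unit $1\in\Hh_n^t$ for $t>0$.
\item For $0<t\leq\infty$ there are exact sequences, natural in $t$,
\[
 0\to H_q(\Lambda^t)\xrightarrow{\iota}\Hh_q^t\to H^{1-q}(\Lambda)\to0.
\]
For $t=\infty$ the map $\iota$ is a ring homomorphism.
\item For $t>0$ there is an isomorphism $\Hh_q^{-t}\cong H^{1-q}(\Lambda,\Lambda^t)$. It identifies the composition $\Hh_q^{-t}\to\Hh_q\to H^{1-q}(\Lambda)$ with the natural map.
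\item The class $\iota(U)$ is invertible in $\Hh_*$.
\end{enumerate}
\end{theorem}

Statements (i)--(iii) are the filtered product, the exact sequence and the Poincar\'e duality for the boundary of a Liouville domain \cite{CFO,CO}. Their form for loop spaces is given in \cite[Sections 1 and 2]{CHO}, and the filtered identification of symplectic homology with $H_*(\Lambda^t)$ is in \cite{AS} and, for Finsler metrics, \cite{GX}. The sequence in (ii) is short because its connecting map is multiplication by the Euler characteristic of $S^n$, which is even.

The ring $\Hh_*$ does not depend on $F$. Uebele's theorem for the round metric provides an invertible element of $\Hh_{2d+n}$, see \cite{Uebele}, \cite[Section 2]{CHO} and \cite{COS}. By (ii) this element is $\iota(U)^2$, which gives (iv).

By (ii), for $0<s<t\leq\infty$ the map $\iota$ identifies the kernel and cokernel of $H_*(\Lambda^s)\to H_*(\Lambda^t)$ with those of $\Hh_*^s\to\Hh_*^t$. We drop $\iota$ from the notation, define $\crl$ on $\Hh_*$ as above, and put $b_k=\crl(U^k)$ for all $k\in\Z$. The two definitions of $a_k$ and $b_k$ agree for $k\geq1$. By (i),
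\begin{equation}\label{eq:subadd}
 \crl(xy)\leq\crl(x)+\crl(y)\qquad\text{if }xy\neq0.
\end{equation}

\begin{lemma}\label{lem:dual}
One has $b_{-1}\leq0$, and $b_{-k}=-a_{k-1}$ for $k\geq2$.
\end{lemma}

\begin{proof}
The class $U^{-1}$ has degree $1$, and $H_1(\Lambda)=0$. So $\Hh_1^t\to\Hh_1$ is onto for all $t>0$, and $b_{-1}\leq0$.

For $k\geq2$ the degree $n-kd$ of $U^{-k}$ is negative, so (ii) identifies $U^{-k}$ with the generator of $H^{(k-1)d}(\Lambda)$. By (iii), it comes from $\Hh_*^{-t}$ exactly when this generator vanishes on $\Lambda^t$. That happens for $t<a_{k-1}$ and fails for $t>a_{k-1}$.
\end{proof}

The doubling inequality will be strict on the set
\begin{equation}\label{eq:Sigma}
 \Sigma=\bigcup_{j\geq1\text{ odd}}(a_{2j-1},\,b_{2j}).
\end{equation}

\begin{lemma}\label{lem:density}
There are $\delta,C_0>0$ such that every interval of length $C_0$ in $(0,\infty)$ contains an interval of length $\delta$ which lies in $\Sigma$.
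\end{lemma}

\begin{proof}
For $j\geq1$ put $g_j=b_{2j}-a_{2j-1}=b_{2j}+b_{-2j}$. By \eqref{eq:subadd},
\[
 b_4\leq b_{2j+4}+b_{-2j},\qquad b_{-4}\leq b_{2j}+b_{-2j-4}.
\]
Thus $g_2\leq g_j+g_{j+2}$. For every odd $j$, one of the intervals in \eqref{eq:Sigma} with index $j$ or $j+2$ therefore has length at least $g_2/2$. By Theorem~\ref{thm:HR} both lie within a bounded distance of $2j\tau$. It remains to prove $g_2>0$.

We have $a_3\leq a_4+b_{-1}\leq a_4$, so it suffices to show $a_4<b_4$. Let $\xi$ generate $H^{4d}(\Lambda)$, so that $h\xi$ generates $H^{4d+n}(\Lambda)$. The number $\ell=a_4$ is the length of a closed geodesic. By \eqref{eq:finite}, some point $x\in S^n$ lies on no closed geodesic of length $\ell$. The class $h$ vanishes on $W=\{\gamma:\gamma(0)\neq x\}$, and $\xi$ vanishes on $\Lambda^{\ell-\varepsilon}$. Hence $h\xi$ vanishes on their union. By Proposition~\ref{prop:morse}(iii) it vanishes on $\Lambda^{\ell+\varepsilon}$, so $b_4>\ell$.
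\end{proof}

\subsection{Tame families}
Put $\kappa=\tau/d$.

\begin{definition}\label{def:tame}
A direct system $(H_*^t)_{t>0}$ of graded vector spaces, with limit $H_*^\infty$, is \emph{tame} if there is a constant $C$ with the following properties.
\begin{enumerate}[label=\textup{(T\arabic*)},leftmargin=3em]
\item A class in $H_q^t$ which vanishes in $H_q^\infty$ already vanishes in $H_q^{t+C}$.
\item The map $H_q^t\to H_q^\infty$ is onto if $t>\kappa q+C$.
\item The map $H_q^t\to H_q^\infty$ is zero if $t<\kappa q-C$.
\end{enumerate}
\end{definition}

For Riemannian metrics the next lemma is proved in \cite{CDZ}, following \cite{OpenAI}, by cutting loops. We deduce it from Theorem~\ref{thm:RFH}, which covers Finsler metrics as well.

\begin{lemma}\label{lem:tame}
The system $H_*(\Lambda^t,\Lambda^0)$ is tame.
\end{lemma}

\begin{proof}
Evaluation splits off the homology of $\Lambda^0$, so we may consider $H_*(\Lambda^t)$. Theorem~\ref{thm:HR} gives (T2) and (T3). It suffices to prove (T1) for the system $\Hh_*^t$ with $t>0$.

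By Theorem~\ref{thm:HR} and Lemma~\ref{lem:dual}, $b_k-k\tau$ is bounded for $k\in\Z$. So there is $C_1$ such that $b_k+b_{-k}+2<C_1$ for all $k$, and such that every $t>0$ admits an integer $k$ with
\[
 0<t+b_{-k}<C_1-1.
\]
The kernel of $\Hh_*^{C_1}\to\Hh_*$ is finite-dimensional, so it vanishes at some level $C_2$.

Let $z\in\Hh_*^t$ vanish in $\Hh_*$, and take $k$ as above. Choose representatives $y_\pm$ of $U^{\pm k}$ at the levels $b_{\pm k}+1$. Both $y_-z$ and $y_+y_--1$ are defined at level $C_1$ and vanish in the limit. Hence they vanish at level $C_2$. Therefore
\[
 z=(y_+y_-)z=y_+(y_-z)=0
\]
at level $C_2+\max\{t,b_k+1\}$. Since $b_k+1<C_1-b_{-k}<C_1+t$, this level is at most $t+C_1+C_2$.
\end{proof}

The following is the argument used for Mayer--Vietoris sequences in \cite{CDZ}.

\begin{lemma}\label{lem:ext}
Let $\cdots\to Q_{q+1}^t\xrightarrow{\partial}P_q^t\xrightarrow{i}H_q^t\xrightarrow{j}Q_q^t\to\cdots$ be exact and natural in $t$. If $P$ and $Q$ are tame, then so is $H$.
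\end{lemma}

\begin{proof}
Choose a common constant $C\geq\kappa$ for $P$ and $Q$.

Let $x\in H_q^t$ vanish in the limit. Then $jx$ vanishes at level $t+C$, so $x=iy$ at that level. If $y$ vanishes in the limit, then $x$ vanishes at level $t+2C$. Otherwise $\kappa q\leq t+2C$ by (T3), and in the limit $y=\partial z$. By (T2), $z$ is represented at level $t+5C$. Then $y-\partial z$ vanishes at level $t+6C$, and so does $x$. This proves (T1).

Let $x\in H_q^\infty$. Represent $jx$ by a class $z$ at level $\kappa q+2C$. The class $\partial z$ vanishes in the limit, so $z=jx'$ at level $\kappa q+3C$. In the limit $x-x'=iy$, and $y$ is represented at level $\kappa q+2C$. This proves (T2).

Let $x\in H_q^t$ with $t<\kappa q-2C$. Then $jx$ vanishes in the limit, so $x=iy$ at level $t+C$. By (T3) for $P$, the class $y$ vanishes in the limit. This proves (T3).
\end{proof}

\section{Equivariant cohomology and the doubling inequality}\label{sec:double}

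\subsection{Odd and even classes}
Put $\Bc=\F[w,h]/(w^n,h^2)$. We use the equivariant Morse theory of the round metric, as in \cite{H84}. The separation of odd and even classes is that of \cite{OpenAI,CDZ}, and we include a proof of the form we need.

\begin{proposition}\label{prop:global}
There are classes $\theta_j\in H_G^{(2j-1)d}(\Lambda,\Lambda^0)$, $j\geq1$, with the following properties.
\begin{enumerate}
\item $H_R^*(\Lambda,\Lambda^0)$ is a free $\Bc$-module with basis $r\theta_1,r\theta_2,\dots$.
\item If $j$ is odd, then $\theta_j$ is a torsion class.
\item If $j$ is even, then $h\,r\theta_j$ lies in the image of $r$.
\item Multiplication by $w^{3n}$ is zero on $H_G^*(\Lambda,\Lambda^0)$.
\end{enumerate}
\end{proposition}

\begin{proof}
For $j\geq0$ let $\Lambda_j$ be the sublevel set of the \emph{round} energy at length $(2j+1)\pi$. Then $\Lambda_0$ retracts equivariantly onto $\Lambda^0$. The $j$-fold great circles form a non-degenerate critical manifold $M_j$ of index $(2j-1)d$, which is a copy of the unit tangent bundle. So for $\Gamma=G$ or $R$,
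\begin{equation}\label{eq:levels}
 \begin{gathered}
 H_\Gamma^*(\Lambda_j,\Lambda_{j-1})\cong H_\Gamma^{*-(2j-1)d}(M_j),\\
 H_\Gamma^q(\Lambda,\Lambda_j)=0\quad\text{for }q<(2j+1)d.
 \end{gathered}
\end{equation}
We call the first group the $j$-th \emph{layer}. By the second line, the Thom class of this layer extends to a class $\theta_j\in H_G^{(2j-1)d}(\Lambda,\Lambda_{j-1})$. We use the same letter for its image in $H_G^*(\Lambda,\Lambda^0)$.

A class in $H_\Gamma^q(\Lambda,\Lambda_{j-1})$ with $q<(2j+1)d$ is determined by its restriction to the $j$-th layer. Moreover,
\begin{equation}\label{eq:inj}
 r\text{ is injective on }H_G^q(\Lambda,\Lambda_j)\text{ for }q\leq2jd+2.
\end{equation}
Indeed, this group is zero unless $d=2$ and $q=2jd+2$, and in that case it is spanned by $\theta_{j+1}$.

\smallskip
{\bf Step 1:} {\it The reflection.}

The quotient $M_j/R$ is the projectivized tangent bundle of $S^n$. The Stiefel--Whitney classes of $S^n$ vanish, so $H_R^*(M_j)=\Bc$. Thus the $j$-th layer for $R$ is generated by the restriction of $r\theta_j$. All connecting homomorphisms for $R$ therefore vanish, and the classes $w^ir\theta_j$ and $hw^ir\theta_j$ with $0\leq i<n$ form a basis. The class $w^nr\theta_j$ has degree $2jd+1<(2j+1)d$ and is zero on the layer, so it is zero. This proves (i).

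\smallskip
{\bf Step 2:} {\it The odd layers.}

For odd $j$ all stabilizers on $M_j$ equal $\Z/j$, and $M_j/G$ is the Grassmannian of planes in $\R^{n+1}$. The quotient map $G\to G/(\Z/j)\cong G$ restricts to the identity on $D$, so it preserves $w$ and $u$. Hence
\[
 H_G^*(M_j)=\F[w,u]/(\bar w_n,\bar w_{n+1}),\qquad\text{where }\sum_i\bar w_i=(1+w+u)^{-1}.
\]
The classes $\bar w_n\theta_j$ and $\bar w_{n+1}\theta_j$ vanish on the layer. So each comes from a class $y\in H_G^q(\Lambda,\Lambda_j)$ with $q\leq2jd+2$. Their images under $r$ are $w^nr\theta_j=0$ and $w^{n+1}r\theta_j=0$. By Step 1 the map $H_R^*(\Lambda,\Lambda_j)\to H_R^*(\Lambda,\Lambda_{j-1})$ is injective, so $ry=0$. Then $y=0$ by \eqref{eq:inj}.

Thus $\F[w,u]\theta_j$ is a quotient of the cohomology of the Grassmannian, a manifold of dimension $2d$. This proves (ii), and it shows that $w^{2n}\theta_j=0$.

\smallskip
{\bf Step 3:} {\it The even layers.}

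For even $j$ the involution $\sigma$ acts trivially on $M_j$. By \eqref{eq:LH} and \eqref{eq:trivial}, $w^n=0$ on $H_G^*(M_j)$, and the Poincar\'e series of $M_j$ satisfy $P_R(x)=(1-x^2)P_G(x)$. Comparison with \eqref{eq:gysinG} shows that $u$ is injective on $H_G^*(M_j)$ and that $r$ is onto. So $H_G^*(M_j)$ is generated over $\F[w,u]$ by $1$ and a lift $\tilde h$ of $h$.

The obstruction to extending $\tilde h\theta_j$ from the layer to $(\Lambda,\Lambda_{j-1})$ lies in $H_G^{2jd+2}(\Lambda,\Lambda_j)$. Its image under $r$ is zero by Step 1, so it vanishes by \eqref{eq:inj}. Let $\eta_j$ be an extension. The classes $r\eta_j$ and $h\,r\theta_j$ have degree $2jd+1$ and agree on the layer, so they are equal. This proves (iii).

\smallskip
{\bf Step 4:} {\it Nilpotence of $w$.}

The classes $\theta_j$ and $\eta_j$ generate all layers, so they generate $H_G^*(\Lambda,\Lambda^0)$ over $\F[w,u]$. For odd $j$ we have already seen that $w^{2n}\theta_j=0$.

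For even $j$, the classes $w^n\theta_j$ and $w^n\eta_j$ vanish on the $j$-th layer and have degree at most $(2j+1)d+2<(2j+3)d$. So they come from $H_G^*(\Lambda,\Lambda_j)$, in degrees where this group equals $\F[w,u]\theta_{j+1}$. By Step 2 they are killed by $w^{2n}$. This proves (iv).
\end{proof}

\subsection{An auxiliary sphere}
Let $G$ act on $S=S^{6n-1}$ by multiplication with the determinant. Then $\sigma$ acts trivially on $S$, while $\rho$ and $\rho\sigma$ act freely. Consider the pairs
\[
 Z^t=(\Lambda^t\times S,\Lambda^0\times S),\qquad Z=(\Lambda\times S,\Lambda^0\times S),
\]
and let $\pi$ denote the projection that forgets $S$.

\begin{lemma}\label{lem:Ztame}
The system $H_*^R(Z^t)$ is tame. For regular $s<t$ the space $H_*^R(Z^t)$ is finite-dimensional, and
\[
 \dim H_*^R(\Lambda^t\times S,\Lambda^s\times S)\leq6n\dim H_*(\Lambda^t,\Lambda^s).
\]
\end{lemma}

\begin{proof}
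Filter $S$ by the spheres $S^0\subset S^1\subset\cdots\subset S^{6n-1}$. Each step adds one free $R$-orbit of cells. So for any $R$-pair $X$, the $i$-th relative term in the $R$-equivariant homology of $X\times S$ is naturally $H_{*-i}(X)$. The dimension statements follow. Tameness follows by induction from Lemmas~\ref{lem:tame} and \ref{lem:ext}, since it is preserved by shifts of degree.
\end{proof}

\begin{lemma}\label{lem:Zglobal}
The space $H_R^*(Z)$ is a free $\Bc$-module with at most two generators in each degree. It has a graded decomposition into $\F[w]$-submodules
\[
 H_R^*(Z)=\Ec\oplus\Oc\oplus h\Oc
\]
with the following properties.
\begin{enumerate}
\item $h\Ec\subset\Ec$, and $\Ec$ lies in the image of $r$.
\item Every class in $\Oc$ is the image under $r$ of a torsion class.
\item $\pi^*r\theta_j\in\Oc$ for odd $j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Gamma=G$ or $R$, and write $H_\Gamma=H_\Gamma^*(\Lambda,\Lambda^0)$. Let $S'=S^{3n-1}\subset S$, with corresponding pair $Z'$, projection $\pi'$ and inclusion $i:Z'\to Z$. The Euler classes of the sphere bundles $\pi'$ and $\pi$ are $w^{3n}$ and $w^{6n}$. They act as zero on $H_\Gamma$ by Proposition~\ref{prop:global}. So the Gysin sequence of $\pi$ is short exact,
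\[
 0\to H_\Gamma\xrightarrow{\pi^*}H_\Gamma^*(Z)\xrightarrow{\pi_!}H_\Gamma\to0,
\]
and so is that of $\pi'$.

The push-forward $i_!$ satisfies $\pi_!i_!=\pi'_!$ and $i_!\pi'^*x=w^{3n}\pi^*x=0$. Hence the formula $\zeta(\pi'_!y)=i_!y$ defines a splitting $\zeta$ of $\pi_!$. It commutes with $r$ and is linear over $H_\Gamma^*(\Lambda)$. Thus $H_\Gamma^*(Z)=\pi^*H_\Gamma\oplus\zeta H_\Gamma$.

Let $\Ec$ be the $\Bc$-span of the classes $\pi^*r\theta_j$ and $\zeta r\theta_j$ with $j$ even. Let $\Oc$ be the $\F[w]$-span of these classes with $j$ odd. All assertions now follow from Proposition~\ref{prop:global}.
\end{proof}

The next lemma is the form of Smith theory that we use.

\begin{lemma}\label{lem:smith}
Let $t\leq t'$ with $2t$ and $2t'$ regular, and put
\[
 \Wc=\im\bigl(H_G^*(Z^{2t'})\to H_G^*(Z^{2t})\bigr),\qquad
 W=\im\bigl(H_R^*(Z^{t'})\to H_R^*(Z^t)\bigr).
\]
Then $\rk w^k\Wc=\dim w^kW$ for every $k\geq0$.
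\end{lemma}

\begin{proof}
The fixed set of $\sigma$ in $Z^{2t}$ is $Z^t$, and $D$ acts freely on its complement. By Proposition~\ref{prop:morse}(iv), restriction to the fixed set is an isomorphism on $H_D^q$ for large $q$. The same holds for $t'$.

We compute the degree $q$ part of $w^k\im\bigl(H_D^*(Z^{2t'})\to H_D^*(Z^{2t})\bigr)$ for large $q$ in two ways. By \eqref{eq:trivial} on the fixed sets, its dimension is $\dim w^kW$. By \eqref{eq:LH} its dimension is $\dim(w^k\Wc)^q+\dim(w^k\Wc)^{q-1}$. The latter equals $\rk w^k\Wc$, because $w^k\Wc$ is finitely generated and $u$ has degree two.
\end{proof}

\subsection{The doubling inequality}
For regular $t$ put
\[
 V(t)=\im\bigl(H_R^*(Z)\to H_R^*(Z^t)\bigr),\qquad
 T(t)=\dim H_R^*(Z^t)-\dim V(t).
\]
By duality, $T(t)$ is the dimension of the kernel of $H_*^R(Z^t)\to H_*^R(Z)$.

For a finite-dimensional module $V$ over $\F[w]/(w^n)$ put
\[
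 \Phi(V)=\dim V-n\dim w^{n-1}V.
\]
This is the total dimension of the cyclic summands of length less than $n$. So $\Phi$ is additive on direct sums, and $\Phi(V)\geq0$, with equality exactly when $V$ is free. Write $\Phi(t)=\Phi(V(t))$. Both $T$ and $\Phi$ are locally constant on the regular values.

\begin{lemma}\label{lem:bounds}
The function $\Phi$ is bounded. There is $C>0$ such that for all regular $t$,
\begin{equation}\label{eq:window}
 T(t)\leq6n\sum_{t<L(c)<t+C}\mu(c),
\end{equation}
where the sum runs over all closed geodesics, prime or not.
\end{lemma}

\begin{proof}
Let $C'$ be the constant of Definition~\ref{def:tame} for the system $H_*^R(Z^t)$. The map $H_R^q(Z)\to H_R^q(Z^t)$ is injective if $\kappa q<t-C'$ and zero if $\kappa q>t+C'$.

Choose a homogeneous basis of $H_R^*(Z)$ over $\F[w]/(w^n)$. By Lemma~\ref{lem:Zglobal} it has at most four elements in each degree. Then $\dim V(t)$ is at most $n$ times the number of basis elements of degree at most $(t+C')/\kappa$. Also, $\dim w^{n-1}V(t)$ is at least the number of basis elements of degree less than $(t-C')/\kappa-n$. These two numbers differ by a bounded amount, so $\Phi$ is bounded.

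Choose a regular $t'\in(t+C',t+C'+1)$. By (T1), the kernel of $H_*^R(Z^t)\to H_*^R(Z)$ is the image of the boundary map from $H_{*+1}^R(\Lambda^{t'}\times S,\Lambda^t\times S)$. Lemma~\ref{lem:Ztame} and Proposition~\ref{prop:morse}(i) now give \eqref{eq:window} with $C=C'+1$.
\end{proof}

\begin{proposition}\label{prop:double}
Let $2t$ be regular. Then $T(2t)\geq T(t)$. If $T(2t)=T(t)$, then $\Phi(2t)\geq\Phi(t)$. If $T(2t)=T(t)$ and $2t\in\Sigma$, then $\Phi(2t)>\Phi(t)$.
\end{proposition}

\begin{proof}
Put $X=Z^{2t}$. Let $\Tc$ be the torsion submodule of $H_G^*(X)$ and let $p=\dim r(\Tc)$. Let $V_\Ec$ and $V_\Oc$ be the images of $\Ec$ and $\Oc$ in $H_R^*(X)$. By Lemma~\ref{lem:Zglobal},
\[
 V(2t)=V_\Ec+V_\Oc+hV_\Oc,\qquad hV_\Ec\subset V_\Ec,\qquad V_\Oc\subset r(\Tc).
\]

\smallskip
{\bf Step 1:} {\it Monotonicity of $T$.}

Lemma~\ref{lem:smith} with $t'=t$ gives $\rk H_G^*(X)=\dim H_R^*(Z^t)$. So \eqref{eq:count} reads
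\begin{equation}\label{eq:exact}
 T(2t)+\dim V(2t)=T(t)+\dim V(t)+2p.
\end{equation}
Now choose $t'$ large, with $2t'$ regular. By (T1) and duality, the space $W$ in Lemma~\ref{lem:smith} is then $V(t)$. The corresponding module $\Wc$ satisfies
\[
 \rk\Wc=\dim V(t),\qquad\rk w^{n-1}\Wc=\dim w^{n-1}V(t).
\]
It contains the restrictions of all classes in $H_G^*(Z)$, so $V_\Ec+V_\Oc\subset r(\Wc)$. By \eqref{eq:special} and the inclusion $V_\Oc\subset r(\Tc)$,
\begin{equation}\label{eq:two}
 \dim(V_\Ec+V_\Oc)\leq\dim V(t)+p,\qquad
 \dim hV_\Oc\leq\dim V_\Oc\leq p.
\end{equation}
Adding these gives $\dim V(2t)\leq\dim V(t)+2p$. With \eqref{eq:exact} we obtain $T(2t)\geq T(t)$.

\smallskip
{\bf Step 2:} {\it The case of equality.}

Suppose that $T(2t)=T(t)$. Then all inequalities in \eqref{eq:two} are equalities, and
\[
 V(2t)=(V_\Ec+V_\Oc)\oplus hV_\Oc.
\]
In particular $V_\Oc=r(\Tc)$, and $h$ is injective on $V_\Oc$. Since
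\[
 h(V_\Ec\cap V_\Oc)\subset V_\Ec\cap hV_\Oc=0,
\]
we get $V_\Ec\cap V_\Oc=0$. Thus, as $\F[w]$-modules,
\[
 V(2t)=V_\Ec\oplus V_\Oc\oplus hV_\Oc,\qquad hV_\Oc\cong V_\Oc,
\]
and $\dim V_\Ec=\dim V(t)$.

The space $w^{n-1}V_\Ec$ lies in $r(w^{n-1}\Wc)$ and meets $r(\Tc)=V_\Oc$ only in zero. Applying \eqref{eq:special} to $w^{n-1}\Wc$ gives
\[
 \dim w^{n-1}V_\Ec\leq\dim w^{n-1}V(t).
\]
Hence $\Phi(V_\Ec)\geq\Phi(t)$, and
\begin{equation}\label{eq:Phi}
 \Phi(2t)\geq\Phi(t)+2\Phi(V_\Oc).
\end{equation}

\smallskip
{\bf Step 3:} {\it Strictness on $\Sigma$.}

Suppose in addition that $a_{2j-1}<2t<b_{2j}$ with $j$ odd. Let $\theta\in V_\Oc$ be the restriction of $\pi^*r\theta_j$ to $X$.

By Proposition~\ref{prop:global}(i), $r\theta_j$ is not divisible by $w$. By \eqref{eq:gysinR} it therefore maps to the generator of $H^{(2j-1)d}(\Lambda,\Lambda^0)$. This generator is non-zero on $\Lambda^{2t}$, since $2t>a_{2j-1}$. So $\theta$ has non-zero image in the ordinary cohomology of $(\Lambda^{2t},\Lambda^0)\times\{\text{point}\}$. It follows that $\theta$ is not divisible by $w$.

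The class $hw^{n-1}r\theta_j$ is killed by $w$. By \eqref{eq:gysinR} it is the transfer of a class in $H^{2jd+n}(\Lambda,\Lambda^0)$. That class vanishes on $\Lambda^{2t}$, since $2t<b_{2j}$. Therefore $hw^{n-1}\theta=0$. As $h$ is injective on $V_\Oc$, we obtain $w^{n-1}\theta=0$.

In a free module over $\F[w]/(w^n)$, every element killed by $w^{n-1}$ is divisible by $w$. So $V_\Oc$ is not free, and \eqref{eq:Phi} gives $\Phi(2t)>\Phi(t)$.
\end{proof}

\section{Proof of main results}\label{sec:proofs}

\subsection{The weighted estimate and bumpy metrics}

\begin{proof}[Proof of Theorem~\ref{thm:weighted}]
Let $M=1+\sup\Phi$ and $\Psi=MT+\Phi\geq0$. By Proposition~\ref{prop:double}, every regular $s$ satisfies
\[
 \Psi(s)\geq\Psi(s/2),\qquad\text{and}\qquad\Psi(s)\geq\Psi(s/2)+1\quad\text{if }s\in\Sigma.
\]

\smallskip
{\bf Step 1:} {\it A lower bound for the average of $T$.}

Put $J(t)=\int_t^{2t}\Psi(s)\,ds/s$. For $t\geq C_0$, Lemma~\ref{lem:density} shows that $\Sigma\cap[2t,4t]$ has measure at least $\delta t/C_0$. Hence
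\[
 J(2t)-J(t)=\int_{2t}^{4t}\bigl(\Psi(s)-\Psi(s/2)\bigr)\frac{ds}s\geq\frac{\delta}{4C_0}.
\]
By iteration, $J(t)$ is at least a positive multiple of $\log t$ for large $t$. Since $\Phi$ is bounded, there is $a'>0$ such that
\begin{equation}\label{eq:average}
 \int_t^{2t}T(s)\,ds\geq a'\,t\log t\qquad\text{for all large }t.
\end{equation}

\smallskip
{\bf Step 2:} {\it Comparison with the closed geodesics.}

Integrate \eqref{eq:window} over $[t,2t]$. A given closed geodesic contributes on a set of measure at most $C$, so
\[
 \int_t^{2t}T(s)\,ds\leq6nC\sum_{L(c)<2t+C}\mu(c).
\]
Together with \eqref{eq:average} this proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bumpy}]
By Proposition~\ref{prop:morse}(ii), the left side in Theorem~\ref{thm:weighted} equals
\[
 4\sum_{c\in\Pc}\Bigl\lfloor\frac t{L(c)}\Bigr\rfloor\leq4t\sum_{c\in\Pc,\ L(c)\leq t}\frac1{L(c)}.
\]
This gives the first assertion. The second follows from the identity
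\begin{equation}\label{eq:abel}
 \sum_{c\in\Pc,\ L(c)\leq t}\frac1{L(c)}=\frac{N(t)}t+\int_0^t\frac{N(s)}{s^2}\,ds.\qedhere
\end{equation}
\end{proof}

\subsection{Arbitrary reversible metrics}

\begin{proof}[Proof of Theorem~\ref{thm:all}]
Suppose that $\sum_{c\in\Pc}1/L(c)<\infty$. Then \eqref{eq:finite} holds. For $s<t$ we have
\[
 \frac{N(t)}t\leq\frac{N(s)}t+\sum_{c\in\Pc,\ L(c)>s}\frac1{L(c)},
\]
so $N(t)=o(t)$. With $C$ as in \eqref{eq:window}, choose $t_0$ such that
\begin{equation}\label{eq:tail}
 \sum_{c\in\Pc,\ L(c)>t_0}\frac1{L(c)}<\frac1{2C}.
\end{equation}
Call a prime closed geodesic \emph{long} if its length exceeds $t_0$, and \emph{short} otherwise.

\smallskip
{\bf Step 1:} {\it Large values of $T$ require long geodesics.}

There are finitely many short geodesics. Each has a bounded number of iterates with length in any interval of length $C$, and by Proposition~\ref{prop:morse}(ii) their weights $\mu$ are bounded. So their contribution to the right side of \eqref{eq:window} is at most a constant $b$ independent of $t$. Consequently, if $s$ is regular and $T(s)>b$, then $(s,s+C)$ contains the length of an iterate of a long geodesic.

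\smallskip
{\bf Step 2:} {\it The function $T$ is large on long intervals.}

By \eqref{eq:average}, $T$ is unbounded. Since it is locally constant, $T>b$ on some interval $(\alpha,\beta)$ of regular values. By Proposition~\ref{prop:double}, $T>b$ at every regular point of
\[
 I_k=(2^k\alpha,2^k\beta),\qquad k\geq0.
\]

\smallskip
{\bf Step 3:} {\it The long geodesics cannot cover these intervals.}

A long geodesic $c$ has at most $(|I_k|+C)/L(c)+1$ iterates with length in $(2^k\alpha,2^k\beta+C)$. It has none if $L(c)>2^k\beta+C$. The length of each iterate lies in $(s,s+C)$ only for a set of $s$ of measure at most $C$. Steps 1 and 2 and \eqref{eq:tail} therefore give
\[
 |I_k|\leq\frac{|I_k|+C}2+C\,N(2^k\beta+C).
\]
Since $|I_k|=2^k(\beta-\alpha)$ and $N(t)=o(t)$, this fails for large $k$. Hence the sum diverges.

Finally, if $N(t)(\log t)^{1+\varepsilon}/t$ were bounded, the sum would converge by \eqref{eq:abel}.
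\end{proof}

\subsection{Quotients and three-manifolds}

\begin{proof}[Proof of Corollary~\ref{cor:quot}]
Let $S^n\to M$ be a covering of degree $k$, and lift the metric. The lift of a bumpy metric is bumpy. A prime closed geodesic $\tilde c$ on $S^n$ projects to an iterate of a prime closed geodesic $c$ on $M$, so $L(c)\leq L(\tilde c)$. At most $k$ distinct geodesics $\tilde c$ give the same $c$. Hence
\[
 \sum_{L(\tilde c)\leq t}\frac1{L(\tilde c)}\leq k\sum_{L(c)\leq t}\frac1{L(c)},
\]
which proves the first assertion.

A closed three-manifold with finite fundamental group is covered by $S^3$, by Perelman's solution of the Poincar\'e conjecture \cite{MT}. If the fundamental group is infinite, Rademacher and Taimanov proved \eqref{eq:prime} for every Finsler metric \cite{RT}. The sum then diverges by \eqref{eq:abel}.
\end{proof}

\end{document}
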